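\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[left=2.7cm,right=2.7cm,top=3.5cm,bottom=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\sX}{\mathscr X}
\newcommand{\fl}{\mathfrak l}
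\newcommand{\fd}{\mathfrak d}
\newcommand{\fm}{\mathfrak m}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Pol}{\mathrm{Pol}}
\newcommand{\Nm}{\mathrm{N}}
\DeclareMathOperator{\Orb}{Orb}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Iwasawa's $\mu$-invariant in $S_n$-extensions]{Zeta values of totally real orders and\\ Iwasawa's $\mu$-invariant in $S_n$-extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11R23, 11R42, 11F27, 11F33}

\begin{abstract}
Let $p$ be an odd prime and let $L$ be a CM field containing the $p$th roots of unity. We prove that if Iwasawa's $\mu=0$ conjecture holds for $L$, then for every $n\geq2$ it holds for infinitely many extensions of $L$ of degree $n$ with Galois group $S_n$. The extensions can be chosen with bounded $\lambda$-invariant and with prescribed local behavior away from $p$, and their number grows at least like a power of the discriminant. The result is unconditional when $L$ is abelian over $\Q$. For the proof, we assemble the zeta values of orders of degree $n$ over the real subfield of $L$ into a family of modular forms, and show that its constant term at the cusp $0$ is a product of $n$ zeta values of that subfield.
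\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $p$ be an odd prime and let $L$ be a number field. For large $r$, the exponent of $p$ in the class number of the $r$th layer of the cyclotomic $\Z_p$-extension of $L$ is $\mu(L)p^r+\lambda(L)r$ plus a constant. Iwasawa conjectured that $\mu(L)=0$. Ferrero and Washington proved this when $L$ is abelian over $\Q$ in \cite{FW}, and Sinnott gave a second proof in \cite{Sin}. Both arguments use explicit formulas for the $p$-adic $L$-functions of Dirichlet characters.

Iwasawa showed in \cite{Iwa} that the vanishing of $\mu$ passes to subfields and to Galois extensions of $p$-power degree. Starting from abelian fields, these operations only produce solvable extensions of $\Q$. The conjecture also holds when $L$ has a single prime above $p$ and class number prime to $p$, and it can be verified numerically for individual fields. To our knowledge, it has been an open problem to carry the vanishing of $\mu$ up any infinite family of non-solvable extensions of fixed degree, even when the base is the cyclotomic field $\Q(\mu_p)$.

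In this paper, we solve this problem for the symmetric groups, over every CM field containing $\mu_p$. We make no assumption on the class number of the base, on the splitting of $p$, or on the relation between $p$ and the degree. The method proves that suitable extensions exist, and bounds their discriminants. It does not decide Iwasawa's conjecture for an extension given in advance.

The main ingredient is a family of modular forms whose Fourier coefficients involve the zeta functions of the extensions, and whose constant terms involve only the zeta function of the base.

\subsection{Cohen's Eisenstein series and real quadratic fields}
The simplest such family is classical. For even $k\geq2$, Cohen \cite{Coh} constructed a modular form
\[
\zeta(1-2k)+\sum_{D>0}H(k,D)q^D
\]
of weight $k+1/2$, where $H(k,D)=L(1-k,\chi_D)$ if $D$ is a fundamental discriminant. By a principle that goes back to Serre \cite{Ser}, congruences satisfied by the non-constant coefficients of a family of modular forms are inherited by the constant term. Here, it says that if the $p$-adic $L$-functions of all the $\chi_D$ were divisible by $p$, the same would be true of the $p$-adic zeta function of $\Q$.

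Over $\Q$ this is of no use for Iwasawa's conjecture, as quadratic fields are abelian. Its contrapositive, however, deduces the vanishing of a $\mu$-invariant of some extension from the vanishing of a $\mu$-invariant of the base. We construct a substitute for Cohen's series in every degree and over every totally real field.

\subsection{The generating series in degree $n$}\label{subsec: series}
Let $K$ be a totally real field of degree $d$, with ring of integers $\cO$ and different $\fd$. For a prime $v$ of $K$, let $q_v$ be its norm. Fix $n\geq2$ and put $\nu=n(n-1)/2$. Let $\Pol_n$ be the affine space of monic polynomials $f=z^n+a_1z^{n-1}+\dots+a_n$, and let
\[
Q(f)=a_1^2-2a_2
\]
be the sum of the squares of the roots of $f$. Fix a totally positive $\xi\in\fd^{-1}$ such that $b=\Nm(\xi\fd)$ is prime to $p$, and put $s(f)=\Tr_{K/\Q}(\xi Q(f))\in\Z$ for $f\in\Pol_n(\cO)$.

A \emph{local condition} at $v$ is a residue class $\Omega_v\subset\Pol_n(\cO_v)$ modulo a power of $v$ on which the $\cO_v$-algebra $\cO_v[z]/(f)$ is isomorphic to a fixed reduced algebra $R_v$. In Definition \ref{def: epsilon} we attach to it an explicit polynomial $\varepsilon_v(t)\in1+t\Z[t]$.

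Consider local conditions at the primes of a finite set $\Sigma$, and assume that at least one $R_v$ is a domain. Let $N_0\geq1$ be an integer such that every $\Omega_v$ is a union of classes modulo $N_0$. Let $\cP$ be the set of $f\in\Pol_n(\cO)$ which satisfy the conditions and have only real roots under every embedding of $K$. Each $f\in\cP$ is irreducible, so $R_f=\cO[z]/(f)$ is an order in a totally real field $F_f$. Let $\zeta_{R_f}$ be the Dirichlet series counting the ideals of $R_f$ by their index, and define
\[
\cF_k(\tau)=\sum_{f\in\cP}\zeta_{R_f}(1-k)\,q^{s(f)/2},\qquad q^{1/2}=e^{\pi i\tau}.
\]
The function $s$ is positive on $\cP$ and takes each value finitely many times. To obtain integral weights, we let $\theta=\sum_{j\in\Z}q^{j^2/2}$ and choose $0\leq r<8$ with $dn+r\equiv0\pmod 8$.

\begin{theorem}\label{thm: modularity}
Let $k>n$ be divisible by $4$. Then $\cF_k\theta^r$ is a holomorphic modular form on $\Gamma(8N_0^2b^{n^2})$ of weight $W_k=(dn+r)/2+d\nu k$. Its constant term at the cusp $0$ is
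\[
b^{-n/2-\nu k}\prod_{v\in\Sigma}\vol(\Omega_v)\,\varepsilon_v(q_v^{-k})\ \prod_{j=1}^n\zeta_K(1-jk),
\]
where $\Pol_n(\cO_v)$ has volume $1$.
\end{theorem}

\subsection{Vanishing of $\mu$ in $S_n$-extensions}
Let $\Lambda=\Z_p[[T]]$ and put $T_j=(1+T)^j-1$. Let $K_\infty$ be the cyclotomic $\Z_p$-extension of $K$. If $F/K$ is totally real and $F\cap K_\infty=K$, the $p$-adic zeta function of $F$ has the form $G_F(T)/T$ with $G_F\in\Lambda$. For a prime $v\nmid p$, let $[v]\in\Lambda^\times$ be the series interpolating $q_v^k$. The normalizations are recalled in Section \ref{subsec: Iwasawa series}. Letting $k$ vary in Theorem \ref{thm: modularity}, we obtain the following relation between $K$ and its extensions.

\begin{theorem}\label{thm: ideal}
Let $\Sigma=\Sigma_0\sqcup\{\fl\}$ consist of primes not dividing $p$. Assume that $\fl$ is inert in $K_\infty$ and that $\Omega_\fl$ is a class of Eisenstein polynomials modulo $\fl^2$. Then the ideal of $\Lambda$ generated by the series $G_{F_f}$, for $f\in\cP$, contains
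\[
\Psi=\prod_{v\in\Sigma_0}\varepsilon_v([v]^{-1})\ \prod_{j=1}^nG_K(T_j).
\]
\end{theorem}

In general, neither the factors $G_K(T_j)$ nor the local factors are units. On the other hand, $\Lambda/p$ is a domain, and the local factors are never divisible by $p$. This leads to our main result. By the Galois group of an extension we mean that of its normal closure.

\begin{theorem}\label{thm: main}
Let $p$ be an odd prime, let $L$ be a CM field containing $\mu_p$ with $\mu(L)=0$, and let $K$ be its maximal real subfield, of degree $d$. Let $n\geq2$, and let $A_v$ be an \'etale $K_v$-algebra of degree $n$ for each $v$ in a finite set $S$ of primes of $K$ not dividing $p$. There is a constant $C$ such that infinitely many totally real extensions $F/K$ of degree $n$ satisfy:
\begin{enumerate}
\item $F/K$ and $FL/L$ have Galois group $S_n$.
\item $F\otimes_KK_v\simeq A_v$ for all $v\in S$.
\item $\mu(FL)=0$ and $\lambda(FL)\leq C$.
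\end{enumerate}
More precisely, if $\eta<1/(6dn(n-1))$ and $X$ is large enough, at least $X^\eta$ such fields $F$ have discriminant at most $X$.
\end{theorem}

Together with the theorem of Ferrero and Washington, this gives an unconditional statement.

\begin{corollary}\label{cor: abelian}
Let $p$ be an odd prime, let $n\geq2$, and let $L\supset\mu_p$ be an abelian number field. Then Iwasawa's $\mu=0$ conjecture holds for infinitely many CM extensions $L'/L$ of degree $n$ with Galois group $S_n$. Moreover, Conjecture A of Coates and Sujatha holds at $p$ over each $L'$ for every elliptic curve over $L'$ with a rational point of order $p$.
\end{corollary}

\begin{remark}
Take $L=\Q(\mu_p)$ with $p$ irregular, and $n\geq5$. The fields $L'$ lie in no solvable extension of $\Q$. They are totally ramified over $L$ at some prime, so their class numbers are divisible by $p$. Thus, none of the criteria recalled above applies to them. We note that for $n\geq3$ our results do not control the $\mu$-invariant of the normal closure of $L'/L$, and that we treat neither $p=2$ nor local conditions at $p$.
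\end{remark}

\subsection{Related results in the literature}
For quadratic extensions, modular forms of half-integral weight have long been used to produce trivial Iwasawa modules. See the works of Ono \cite{Ono}, Byeon \cite{Bye}, and Assim and Bouazzaoui \cite{AB} on real quadratic fields. Relative class numbers of CM extensions of a totally real field are studied by Naito \cite{Nai}, Takai \cite{Tak}, and Ho\`ang \cite{Hoa}. These papers concern the $p$-divisibility of a single $L$-value, whereas we work with the whole Iwasawa series modulo $p$, and in arbitrary degree. In another direction, Geng and Zhai \cite{GZ} recently proved Greenberg's $\mu=0$ conjecture for a fixed elliptic curve over $\Q$ and all large $p$.

Several ingredients of our proof come from earlier work. Integrating a trace formula kernel over the mirabolic group, so that Dedekind zeta functions appear, is the method of Jacquet and Zagier \cite{JZ}. The relation between the resulting local integrals and zeta functions of orders is due to Yun \cite{Yun}. At the real places, we start from the Gaussian test function for the Jacquet--Rallis trace formula, which Mihatsch, Sankaran, and Yang \cite{MSY} constructed from the forms of Kudla and Millson. We include a proof of the version we need, and combine it with the change of variables used by Anderson \cite{And} for Selberg's integral. The passage from Fourier coefficients to constant terms follows the strategy of Serre \cite{Ser} and of Deligne and Ribet \cite{DR}.

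There is also a geometric way to think about $\cF_k$, although the proofs do not rely on it. An integral matrix with characteristic polynomial in $\cP$ determines a compact flat in a locally symmetric space for $\GL_n$, and partial zeta values are the periods of Eisenstein classes along such flats, see \cite{BCG}. From this point of view, $\cF_k$ pairs an Eisenstein class with a generating series of flats.

\subsection{Structure of the paper}
Section \ref{sec: orbital} introduces the orbital integrals for the mirabolic group and computes them at the finite places. Section \ref{sec: Gaussian} constructs a test function at the real places whose orbital integrals are supported on polynomials with real roots. These computations are used in Section \ref{sec: modularity} to prove Theorem \ref{thm: modularity}. In Section \ref{sec: Iwasawa} we prove an effective form of Theorem \ref{thm: ideal}, and in Section \ref{sec: mu} we deduce Theorem \ref{thm: main} and Corollary \ref{cor: abelian}.

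\section{Orbital integrals for the mirabolic group}\label{sec: orbital}

In this section, we describe the action of the mirabolic group on $n\times n$ matrices by conjugation. We then define its orbital integrals and relate them to zeta functions of orders.

\subsection{Coordinates on cyclic matrices}
Let $V=\mathrm M_n$, and let $c\colon V\to\Pol_n$ be the characteristic polynomial. We write $Q(X)=\tr X^2=Q(c(X))$. Let $e$ be the first standard column vector and let $P\subset\GL_n$ be its stabilizer. Put $m=n-1$, and embed $\GL_m$ in $P$ by $h\mapsto\diag(1,h)$. Write
\[
X=\begin{pmatrix}a&\beta'\\ \beta&Y\end{pmatrix},\qquad Y\in\mathrm M_m.
\]
Let $\kappa(X)$ be the $m\times m$ matrix with columns $\beta,Y\beta,\dots,Y^{m-1}\beta$, and let $\kappa'(X)$ be the one with rows $\beta',\beta'Y,\dots,\beta'Y^{m-1}$. Define
\[
\delta(X)=\det(e,Xe,\dots,X^{n-1}e)=\det\kappa(X),\qquad\delta'(X)=\det\kappa'(X).
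\]
For $g\in P$ and $h\in\GL_m$, we have
\begin{equation}\label{eq: equivariance}
\delta(gXg^{-1})=\det(g)\delta(X),\quad\kappa(hXh^{-1})=h\kappa(X),\quad\kappa'(hXh^{-1})=\kappa'(X)h^{-1}.
\end{equation}
Let $V^\circ\subset V$ be the open subscheme where $\delta$ is invertible. Let $C_f$ be the matrix of multiplication by $z$ modulo $f$ in the basis $1,z,\dots,z^{n-1}$. We use the standard volume forms on affine spaces, and left invariant volume forms $dg$ on $P$ and $d^\times\kappa$ on $\GL_m$ which are generators over $\Z$.

\begin{lemma}\label{lemma: coordinates}
The following statements hold over $\Z$.
\begin{enumerate}
\item The map $(g,f)\mapsto gC_fg^{-1}$ is an isomorphism $P\times\Pol_n\to V^\circ$. Under it, $\delta=\det g$ and $dX=\pm\,dg\,df$.
\item For fixed $(\beta,Y)$, the map $(a,\beta')\mapsto c(X)$ is affine, with determinant $\pm\delta(X)$.
\item The map $X\mapsto(\kappa,f_1,f)=(\kappa(X),c(Y),c(X))$ is an isomorphism $V^\circ\to\GL_m\times\Pol_m\times\Pol_n$. Under it, $dX=\pm\,d^\times\kappa\,df_1\,df$.
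\end{enumerate}
\end{lemma}
\begin{proof}
The inverse of the map in (1) sends $X$ to $((e,Xe,\dots,X^{n-1}e),c(X))$. Expanding along the first row and column gives
\[
c(X)=(z-a)c(Y)-\beta'\operatorname{adj}(z-Y)\beta=(z-a)c(Y)-\sum_{j=0}^{m-1}p_j(z)\,\beta'Y^j\beta,
\]
where $p_j$ is monic of degree $m-1-j$ and depends only on $Y$. This proves (2). When $\delta$ is invertible, $\beta$ is the first column of $\kappa$ and $Y=\kappa C_{f_1}\kappa^{-1}$. Together with (2), this gives the isomorphism in (3).

In (1) and (3), the two volume forms vanish nowhere and are invariant under $P$ and $\GL_m$, respectively. Their ratio is therefore a unit on an affine space over $\Z$, hence equal to $\pm1$.
\end{proof}

\subsection{Orbital integrals}
Fix an integer $k\geq2$. For a function $\varphi$ on $V(\R)$ or $V(K_v)$, define
\[
\Orb(\varphi,f)=\int_P\varphi(gC_fg^{-1})\,|\det g|^{k-1}\,dg.
\]
Over $\R$ we use the measure given by the form $dg$. Over $K_v$ we use the left Haar measure for which $P(\cO_v)$ has volume $1$. By Lemma \ref{lemma: coordinates}, over $\R$ we have
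\begin{equation}\label{eq: pushforward}
\int_{\Pol_n}\Orb(\varphi,f)h(f)\,df=\int_V\varphi(X)h(c(X))\,|\delta(X)|^{k-1}\,dX
\end{equation}
for bounded continuous $h$ and Schwartz $\varphi$. Parts (2) and (3) give two further parametrizations of the fiber $c(X)=f$ in $V^\circ$, and with them
\begin{equation}\label{eq: fiber}
\Orb(\varphi,f)=\int\varphi(X)\,|\delta|^{k-2}\,d\beta\,dY=\int_{\Pol_m}\int_{\GL_m}\varphi(X)\,|\delta|^{k-1}\,d^\times\kappa\,df_1.
\end{equation}

\begin{lemma}\label{lemma: decay}
If $\varphi$ is a Schwartz function on $V(\R)$, then $\Orb(\varphi,f)$ is continuous in $f$ and $\Orb(|\varphi|,f)$ is rapidly decreasing.
\end{lemma}
\begin{proof}
On the fiber over $f$ we have $\|f\|\ll(1+\|X\|)^n$. Thus, for every $A>0$,
\[
|\varphi(X)|\ll_A(1+\|f\|)^{-A}(1+\|(\beta,Y)\|)^{-A}.
\]
As $\delta$ is a polynomial in $(\beta,Y)$ and $k\geq2$, both claims follow from the first formula in \eqref{eq: fiber} and dominated convergence.
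\end{proof}

\subsection{Zeta functions of orders}
For $f\in\Pol_n(\cO_v)$ and $R=\cO_v[z]/(f)$, put $Z_v(f,k)=\sum_I[R:I]^{-k}$, where $I$ runs over the ideals of finite index. The first part of the next lemma is a variant of a computation in \cite[Section 4]{Yun}.

\begin{lemma}\label{lemma: finite places}
Let $\mathbf 1$ be the characteristic function of $V(\cO_v)$. For $f\in\Pol_n(\cO_v)$, we have $\Orb(\mathbf 1,f)=(1-q_v^{-nk})Z_v(f,k)$. Moreover,
\[
\int_{\Pol_n(\cO_v)}Z_v(f,k)\,df=\prod_{j=1}^n(1-q_v^{-jk})^{-1}.
\]
\end{lemma}
\begin{proof}
Let $\varpi$ be a uniformizer, and identify $\cO_v^n$ with $R$, so that $e=1$. The map $g\mapsto M=g^{-1}\cO_v^n$ identifies $P(\cO_v)\backslash P(K_v)$ with the set of lattices in which $1$ is a primitive vector. The matrix $gC_fg^{-1}$ is integral exactly when $M$ is stable under $R$. In that case, $M\supset R$ and $[M:R]=|\det g|^{-1}$. The adjoint action of $g$ on the Lie algebra of $P$ has determinant $(\det g)^{-1}$, so $P(\cO_v)g$ has volume $|\det g|$. Hence,
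\[
\Orb(\mathbf 1,f)=\sum_M[M:R]^{-k},
\]
summed over the $R$-stable lattices in which $1$ is primitive. Every $R$-stable lattice containing $R$ is uniquely of the form $\varpi^{-j}M$, with $j\geq0$ and $M$ as in this sum. The coefficient of $z^{n-1}$ in a product defines a perfect pairing on $R$. Duality for this pairing matches the $R$-stable lattices containing $R$ with the ideals of finite index, and preserves the index. The first formula follows.

Let $I_n=\int_{V(\cO_v)}|\delta|^{k-1}dX$. The vectors $\beta$ of valuation $j$ have total measure $q_v^{-jm}(1-q_v^{-m})$, and each is $\GL_m(\cO_v)$-equivalent to $\varpi^j$ times the first basis vector. Since $\delta=\det\kappa$, we get
\[
I_n=\sum_{j\geq0}(1-q_v^{-m})q_v^{-jmk}\,I_{n-1},\qquad\text{and so}\qquad I_n=\prod_{j=1}^{n-1}\frac{1-q_v^{-j}}{1-q_v^{-jk}}.
\]
The form $dg$ gives $P(\cO_v)$ the volume $\prod_{j=1}^{n-1}(1-q_v^{-j})$. By Lemma \ref{lemma: coordinates}(1), the integral of $\Orb(\mathbf 1,f)$ is then $\prod_{j=1}^{n-1}(1-q_v^{-jk})^{-1}$, which proves the second formula.
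\end{proof}

For $k$ divisible by $4$, put $\gamma_k=2(k-1)!/(2\pi)^k$. We write $D_F$ for the absolute discriminant of a number field $F$. The rings $\cO_v[z]/(f)$ are Gorenstein, so the results of Yun take the following form.

\begin{theorem}[Yun]\label{thm: Yun}
\leavevmode
\begin{enumerate}
\item Let $f\in\Pol_n(\cO_v)$ be separable, let $R=\cO_v[z]/(f)$, and let $n_i$ be the residue degrees of the field factors of $R\otimes K_v$. There is a polynomial $B_R\in1+t\Z[t]$, equal to $1$ if $R$ is maximal, such that
\[
Z_v(f,k)=B_R(q_v^{-k})\prod_i(1-q_v^{-n_ik})^{-1}.
\]
\item If $f\in\Pol_n(\cO)$ defines a totally real field and $4\mid k$, then
\[
\zeta_{R_f}(1-k)=\gamma_k^{nd}\,\bigl(D_K^n\,\Nm(\disc f)\bigr)^{k-1/2}\,\zeta_{R_f}(k).
\]
\end{enumerate}
\end{theorem}
\begin{proof}
Part (1) is Theorem 2.5 of \cite{Yun}. Part (2) is the functional equation in Theorem 1.2 there, since $R_f$ has absolute discriminant $D_K^n\,\Nm(\disc f)$.
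\end{proof}

In particular,
\begin{equation}\label{eq: order vs field}
\zeta_{R_f}(1-k)=\zeta_{F_f}(1-k)\prod_vB_{R_f\otimes\cO_v}(q_v^{k-1})\in\Q.
\end{equation}

\begin{definition}\label{def: epsilon}
For a local condition $\Omega_v$, with algebra $R_v$ and residue degrees $n_i$, put
\[
\varepsilon_v(t)=B_{R_v}(t)\,\frac{\prod_{j=1}^n(1-t^j)}{\prod_i(1-t^{n_i})}.
\]
\end{definition}

Since $\sum n_i\leq n$, at most $\lfloor n/l\rfloor$ of the $n_i$ are divisible by a given integer $l$. Comparing cyclotomic factors, we see that $\varepsilon_v\in1+t\Z[t]$. For a class of Eisenstein polynomials, $\varepsilon_v=\prod_{j=2}^n(1-t^j)$.

\begin{remark}\label{rmk: Eisenstein class}
The proofs of Theorems \ref{thm: modularity} and \ref{thm: ideal} use only two properties of the local conditions: the polynomial $B_R$ and the degrees $n_i$ are constant on each $\Omega_v$, and some $\Omega_v$ consists of irreducible polynomials. A class of Eisenstein polynomials modulo $v^2$ always has both properties, so we admit it as a local condition even when $v\mid n$.
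\end{remark}

\section{A Gaussian test function at the real places}\label{sec: Gaussian}

In this section, we work over $\R$ and $k\geq4$ is even. We construct an eigenfunction of the Hermite operator whose orbital integrals can be computed exactly.

Write $X=X_++X_-$ for the decomposition $V=V_+\oplus V_-$ into symmetric and antisymmetric matrices, and put $|X|^2=\tr XX^t$. Then $Q(X)=|X_+|^2-|X_-|^2$. The Laplacian and the Hermite operator of $Q$ are
\[
\square=\sum_{i,j}\frac{\partial^2}{\partial X_{ij}\,\partial X_{ji}},\qquad\cH=\pi Q-\frac{\square}{4\pi}.
\]
Let $\mathcal S$ be the space of products of a polynomial with $e^{-\pi|X|^2}$. It is spanned by Hermite functions, which are eigenfunctions of $\cH$. Put $w=n/2+\nu k$, and define
\[
\Phi_k(f)=\begin{cases}\disc(f)^{k-1/2}e^{-\pi Q(f)}&\text{if all the roots of $f$ are real,}\\0&\text{otherwise.}\end{cases}
\]

\begin{proposition}\label{prop: test function}
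There exists $\varphi_k\in\mathcal S$ such that $\cH\varphi_k=w\varphi_k$ and $\Orb(\varphi_k,\cdot)=\Phi_k$.
\end{proposition}

\subsection{The Thom form}
We first record a description of the symmetric matrices $X$ with $\delta(X)\neq0$. They are exactly the matrices $O\diag(\alpha_1,\dots,\alpha_n)O^t$, where $\alpha_1<\dots<\alpha_n$ and $O$ is orthogonal with all $O_{1i}>0$. For such a matrix, putting $\Delta(\alpha)=\prod_{i<j}(\alpha_j-\alpha_i)$, we have
\begin{equation}\label{eq: symmetric}
\delta(X)=\delta'(X)=\det(O)\,\Delta(\alpha)\prod_iO_{1i},\qquad\frac{c(Y)}{c(X)}=e^t(z-X)^{-1}e=\sum_i\frac{O_{1i}^2}{z-\alpha_i}.
\end{equation}
We call $X$ \emph{definite} if it is $\GL_m(\R)$-conjugate to a symmetric matrix. The next lemma is the construction of \cite{MSY}.

\begin{lemma}\label{lemma: MSY}
There exists $\varphi_0\in\mathcal S$ such that, whenever $\delta(X)\delta'(X)\neq0$,
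\[
\int_{\GL_m(\R)}\varphi_0(hXh^{-1})\,\sgn\delta(hXh^{-1})\,d^\times h=\begin{cases}e^{-\pi Q(X)}&\text{if $X$ is definite,}\\0&\text{otherwise.}\end{cases}
\]
\end{lemma}
\begin{proof}
Let $G=\GL_m^+(\R)$ and $\sX=G/\SO_m$. The oriented Euclidean vector bundle $G\times_{\SO_m}V_-\to\sX$ has rank $\nu=\dim\sX$. Let $U$ be its Mathai--Quillen form for the invariant connection (\cite{MQ}, \cite[Section 1.6]{BGV}). This is a closed $G$-invariant $\nu$-form with integral $1$ along the fibers. After rescaling the fibers, its coefficients are polynomials in the fiber variable $x$ times $e^{-2\pi|x|^2}$.

A matrix $X$ defines the section $\sigma_X(g)=[g,(g^{-1}Xg)_-]$. At $g=1$, its covariant derivative in the direction of a symmetric $m\times m$ matrix $A$ is $[X,A]_-$, which is linear in $X$. By $G$-invariance,
\[
\sigma_X^\ast U=\psi(g^{-1}Xg)\,\vol_\sX,\qquad\psi(X)=(\text{polynomial in }X)\cdot e^{-2\pi|X_-|^2}.
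\]
Suppose that $\delta(X)\delta'(X)\neq0$. We compute the integral of this form in three steps.

\emph{Step 1: decay.} By \eqref{eq: equivariance}, we have $g^{-1}=\kappa(g^{-1}Xg)\kappa(X)^{-1}$ and $g=\kappa'(X)^{-1}\kappa'(g^{-1}Xg)$. As $|g^{-1}Xg|^2=Q(X)+2|\sigma_X(g)|^2$, it follows that
\[
|g|+|g^{-1}|\ll_X(1+|\sigma_X(g)|)^m.
\]
Thus, the sets $\{|\sigma_X|\leq\rho\}$ are compact, and their volume grows polynomially in $\rho$. Let $E$ be the radial vector field of the bundle. For $t>0$, Cartan's formula gives
\[
t\,\frac{\partial}{\partial t}(t\sigma_X)^\ast U=d\bigl((t\sigma_X)^\ast\iota_EU\bigr).
\]
In the invariant metric, all the forms involved are bounded by a polynomial in $t$ and $|\sigma_X|$ times $e^{-2\pi t^2|\sigma_X|^2}$, so they are integrable. By Stokes' theorem for complete manifolds \cite{Gaf}, the integral of $(t\sigma_X)^\ast U$ is independent of $t$. By the same bound, the contribution of the complement of any neighborhood of the zeros of $\sigma_X$ tends to $0$ as $t\to\infty$. If the zeros are transverse, the integral is therefore their number, counted with signs.

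\emph{Step 2: the zeros.} There is a zero exactly when $X$ is definite. If $g^{-1}Xg$ is symmetric, then $\kappa'(g^{-1}Xg)=\kappa(g^{-1}Xg)^t$. This says that $\kappa'(X)gg^t=\kappa(X)^t$, which determines $gg^t$. Hence there is at most one zero in $\sX$.

\emph{Step 3: the sign.} Conjugation by $G$ preserves $\sgn\delta$, so we may suppose that $X$ is symmetric. The derivative of $\sigma_X$ at its zero is $J_X\colon A\mapsto[X,A]$. If $[X,A]=0$, then $A$ kills $e,Xe,\dots,X^{n-1}e$, and so $A=0$. Thus the zero is transverse, and $\det J_X$ is a continuous function without zeros on $\{X\in V_+:\delta(X)\neq0\}$.

This set has two components, distinguished by $\sgn\delta$. Indeed, the orthogonal matrices with positive first row and given determinant form a bundle with fiber $\SO_m$ over an orthant of the sphere, and we can apply \eqref{eq: symmetric}. Conjugation by $h_0=\diag(-1,1,\dots,1)\in\GL_m(\R)$ exchanges the two components. It has determinant $(-1)^{m-1}$ on symmetric $m\times m$ matrices and $(-1)^m$ on $V_-$, so it changes the sign of $\det J_X$. Hence $\sgn\det J_X=\pm\sgn\delta(X)$, with a sign independent of $X$.

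We conclude that there is a constant $c_0\neq0$ such that $\int_G\psi(hXh^{-1})\,d^\times h$ is $c_0\sgn\delta(X)$ if $X$ is definite, and $0$ otherwise. Applying this to $X$ and to $h_0Xh_0^{-1}$, we see that $\varphi_0=\psi e^{-\pi Q}/(2c_0)$ has the required integrals. It belongs to $\mathcal S$ because $2|X_-|^2+Q(X)=|X|^2$.
\end{proof}

\begin{lemma}\label{lemma: Anderson}
We have $\Orb(\varphi_0\,\delta'^{\,k-1},\cdot)=\dfrac{\Gamma(k)^n}{\Gamma(nk)}\,\Phi_k$.
\end{lemma}
\begin{proof}
Since $k$ is even, $\delta'^{\,k-1}|\delta|^{k-1}=(\delta\delta')^{k-1}\sgn\delta$. The function $\delta\delta'$ is $\GL_m$-invariant, so it depends only on $(f_1,f)$. The second formula in \eqref{eq: fiber} and Lemma \ref{lemma: MSY} give
\[
\Orb(\varphi_0\,\delta'^{\,k-1},f)=e^{-\pi Q(f)}\int(\delta\delta')^{k-1}\,df_1,
\]
where the integral is over those $f_1$ for which the $\GL_m(\R)$-orbit attached to $(f_1,f)$ contains a symmetric matrix. By \eqref{eq: symmetric}, there are none unless $f$ has distinct real roots $\alpha_i$. In that case, they are the polynomials
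\[
f_1=\sum_it_i\prod_{j\neq i}(z-\alpha_j),\qquad t_i>0,\quad\sum_it_i=1,
\]
and $\delta\delta'=\disc(f)\prod_it_i$. Evaluating at the $\alpha_i$, we see that the linear map $(t_i)\mapsto f_1$ on $\R^n$ has determinant $\pm\Delta(\alpha)$. The leading coefficient of $f_1$ is $\sum t_i$, so $df_1=\disc(f)^{1/2}dt_1\cdots dt_{n-1}$. We conclude with Dirichlet's integral $\int\prod t_i^{k-1}\,dt_1\cdots dt_{n-1}=\Gamma(k)^n/\Gamma(nk)$.
\end{proof}

\subsection{The radial part of the Hermite operator}
It remains to replace the function of Lemma \ref{lemma: Anderson} by an eigenfunction of $\cH$.

\begin{lemma}\label{lemma: radial}
There is a differential operator $\cD$ with polynomial coefficients on $\Pol_n(\R)$ such that
\[
\square\bigl(|\delta|^{k-1}\,h\circ c\bigr)=|\delta|^{k-1}\,(\cD h)\circ c
\]
for all smooth $h$. On polynomials with distinct real roots $\alpha_i$, writing $\partial_i=\partial/\partial\alpha_i$, it is given by
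\[
\cD=\sum_i\partial_i^2+2k\sum_{i<j}\frac{\partial_i-\partial_j}{\alpha_i-\alpha_j}=\Delta^{-2k}\sum_i\partial_i\,\Delta^{2k}\,\partial_i.
\]
\end{lemma}
\begin{proof}
We take gradients with respect to the form $\langle X,X'\rangle=\tr XX'$. The functions
\[
\frac{\square\delta}{\delta},\quad\frac{\langle\nabla\delta,\nabla\delta\rangle}{\delta^2},\quad\frac{\langle\nabla\delta,\nabla a_i\rangle}{\delta},\quad\langle\nabla a_i,\nabla a_j\rangle,\quad\square a_i
\]
are regular on $V^\circ$ and invariant under $P$. By Lemma \ref{lemma: coordinates}(1), they are polynomials in the coefficients $a_i$ of $c(X)$. The first two are homogeneous of degree $-2$ in $X$, so they vanish. The product rule gives the first assertion on $V^\circ$, with
\[
(\cD h)\circ c=\square(h\circ c)+2(k-1)\,\langle\nabla\delta,\nabla(h\circ c)\rangle/\delta.
\]
It extends to $V$ by continuity, as $|\delta|^{k-1}$ is of class $C^2$.

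Put $\cD_1=\sum_{i<j}(\alpha_i-\alpha_j)^{-1}(\partial_i-\partial_j)$. The eigenvalues of $\diag(\alpha)+Z$ are
\[
\alpha_i+Z_{ii}+\sum_{j\neq i}\frac{Z_{ij}Z_{ji}}{\alpha_i-\alpha_j}+O(|Z|^3),
\]
and $\square$ commutes with conjugation. Hence $\square(h\circ c)=\sum_i\partial_i^2h+2\cD_1h$. If $X=g\diag(\alpha)g^{-1}$ with $g\in\GL_n(\R)$, then $\nabla(h\circ c)=g\diag(\partial_ih)g^{-1}$ and $\delta(X)=\det(g)\Delta(\alpha)\prod_i(g^{-1}e)_i$. Therefore $\langle\nabla\delta,\nabla(h\circ c)\rangle/\delta=\cD_1h$, and the formula follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: test function}]
Let $\cH'$ be the transpose of $\pi Q-\cD/(4\pi)$, acting on distributions on the open set $\{\disc\neq0\}\subset\Pol_n(\R)$. Integrating by parts in \eqref{eq: pushforward} and using Lemma \ref{lemma: radial}, we obtain
\[
\Orb(\cH\varphi,\cdot)=\cH'\Orb(\varphi,\cdot)\qquad\text{for }\varphi\in\mathcal S.
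\]
We claim that $\cH'\Phi_k=w\Phi_k$. This only needs to be checked where the roots are real, and there $\Phi_k(f)\,df=e^{-\pi|\alpha|^2}\Delta^{2k}d\alpha$. The operator $\cD$ is symmetric for the measure $\Delta^{2k}d\alpha$, and
\[
\cD e^{-\pi|\alpha|^2}=\bigl(4\pi^2|\alpha|^2-2\pi n-4\pi\nu k\bigr)e^{-\pi|\alpha|^2}.
\]
This proves the claim.

By Lemma \ref{lemma: Anderson}, there is $\varphi\in\mathcal S$ with $\Orb(\varphi,\cdot)=\Phi_k$. Write $\varphi$ as a finite sum of eigenfunctions of $\cH$ with distinct eigenvalues. Their orbital integrals lie in distinct eigenspaces of $\cH'$, and their sum lies in the eigenspace of $w$. So the component $\varphi_k$ with eigenvalue $w$ satisfies $\Orb(\varphi_k,\cdot)=\Phi_k$ on $\{\disc\neq0\}$. By Lemma \ref{lemma: decay}, the equality holds everywhere.
\end{proof}

\section{Modularity of the generating series}\label{sec: modularity}

In this section, we prove Theorem \ref{thm: modularity}. We write $\cF_k$ as an integral of theta series, and then read off its constant term at $0$ from the mean value of its coefficients. We keep the notation of Section \ref{subsec: series}, and $k>n$ is divisible by $4$.

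\subsection{Theta series}
Let $M$ be a lattice with a nondegenerate integral symmetric bilinear form, and put $Q(X)=(X,X)$. As in Section \ref{sec: Gaussian}, we have the operator $\cH=\pi Q-\square/(4\pi)$ on $M\otimes\R$. If $\cH\varphi=W\varphi$ and $\tau=x+iy$, put
\[
\varphi_\tau(X)=y^{\operatorname{rank}(M)/4-W/2}\,\varphi(\sqrt y\,X)\,e^{\pi ixQ(X)}.
\]

\begin{proposition}\label{prop: theta}
Suppose that the signature of $M$ is divisible by $8$. Let $\varphi$ be the product of a polynomial and the Gaussian of a majorant of $Q$, with $\cH\varphi=W\varphi$. For any function $\chi$ on $M/N_0M$, the series $\sum_{X\in M}\chi(X)\varphi_\tau(X)$ transforms with weight $W$ under $\Gamma(8N_0^2|\det M|)$.
\end{proposition}
\begin{proof}
The lattice $M_0=2N_0M$ is even, and its level divides $8N_0^2|\det M|$. The series is a linear combination of theta series of cosets of $M_0$ in its dual. These transform with weight $W$ under the Weil representation of $M_0$, by \cite{Vig} or \cite[Theorem 4.1]{Bor}. In even signature, this representation is trivial on the principal congruence subgroup of that level, see \cite{Str}.
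\end{proof}

\subsection{Integration over the mirabolic group}
Give $V(K)$ the bilinear form $\Tr_{K/\Q}(\xi\tr XX')$, which has signature $dn$. On $V(K\otimes\R)$, consider
\[
\varphi_\infty(X)=\prod_{\sigma\colon K\to\R}\varphi_k\bigl(\sqrt{\sigma(\xi)}\,\sigma(X)\bigr).
\]
It is an eigenfunction of the Hermite operator with eigenvalue $dw$.

For $t>0$, let $f_{(t)}$ be the polynomial whose roots are those of $f$ multiplied by $t$. Since $\delta$ is homogeneous of degree $\nu$, formula \eqref{eq: pushforward} gives $\Orb(\varphi(t\,\cdot),f)=t^{-\nu k}\Orb(\varphi,f_{(t)})$. We also have $\disc f_{(t)}=t^{2\nu}\disc f$. Therefore,
\[
\Orb(\varphi_k(t\,\cdot),f)=t^{\nu(k-1)}\disc(f)^{k-1/2}e^{-\pi t^2Q(f)}
\]
if $f$ has real roots. As $n^2/4-w/2=-\nu(k-1)/2$, the powers of $y$ cancel, and
\begin{equation}\label{eq: archimedean}
\Orb(\varphi_{\infty,\tau},f)=\Nm(\xi)^{\nu(k-1)/2}\,\Nm(\disc f)^{k-1/2}\,q^{s(f)/2}
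\end{equation}
if $f\in\Pol_n(\cO)$ has real roots under every embedding. For all other $f$, this integral vanishes.

Let $\Omega\subset\Pol_n(\widehat\cO)$ be the set defined by the local conditions. Let $\varphi_{\mathrm{fin}}$ be the characteristic function of $\{X\in V(\widehat\cO):c(X)\in\Omega\}$. For $g$ in the adelic group $P(\A_K)$, put
\[
\Theta(\tau,g)=\sum_{X\in V(K)}(\varphi_{\infty,\tau}\otimes\varphi_{\mathrm{fin}})(gXg^{-1}).
\]

\begin{proposition}\label{prop: unfolding}
The integral
\[
\int_{P(\A_K)/P(K)}\Theta(\tau,g)\,|\det g|^{k-1}\,dg
\]
converges absolutely, and equals $\cF_k(\tau)$ times a nonzero constant independent of $\tau$.
\end{proposition}
\begin{proof}
The modular character of $P(\A_K)$ is trivial on $P(K)$, so the left Haar measure descends to the quotient. If $X$ contributes to $\Theta$, then $c(X)\in\Pol_n(\cO)\cap\Omega$. This polynomial is irreducible, and hence $\delta(X)\neq0$. By Lemma \ref{lemma: coordinates}(1), the group $P(K)$ acts simply transitively on the matrices with a given such characteristic polynomial. Unfolding and using Lemma \ref{lemma: finite places}, we obtain
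\[
\zeta_K(nk)^{-1}\sum_{f\in\Pol_n(\cO)\cap\Omega}\zeta_{R_f}(k)\,\Orb(\varphi_{\infty,\tau},f).
\]
Counting all submodules of finite index in $\cO^n$ gives the uniform bound
\begin{equation}\label{eq: uniform}
\zeta_{R_f}(k)\leq\sum_{I\subset\cO^n}[\cO^n:I]^{-k}=\prod_{j=0}^{n-1}\zeta_K(k-j)<\infty.
\end{equation}
Together with Lemma \ref{lemma: decay}, this shows that the unfolded expression converges when $\varphi_{\infty,\tau}$ is replaced by its absolute value. This justifies the computation. The result now follows from \eqref{eq: archimedean} and Theorem \ref{thm: Yun}(2).
\end{proof}

\begin{corollary}\label{cor: modular}
The series $\cF_k\theta^r$ is a holomorphic modular form of weight $W_k$ on $\Gamma(8N_0^2b^{n^2})$.
\end{corollary}
\begin{proof}
For fixed $g$, the sum defining $\Theta(\tau,g)$ is supported on $M_g=V(K)\cap g_{\mathrm{fin}}^{-1}V(\widehat\cO)g_{\mathrm{fin}}$. This lattice is locally isometric to $V(\cO)$, so it is integral and has determinant $\pm b^{n^2}$. The weight given by $\varphi_{\mathrm{fin}}$ factors through $M_g/N_0M_g$, and conjugation by $g_\infty$ is an isometry. We can thus apply Proposition \ref{prop: theta} to $M_g\oplus\Z^r$. It shows that $\Theta(\tau,g)\theta(\tau)^r$ transforms with weight $dw+r/2=W_k$ under $\Gamma(8N_0^2b^{n^2})$.

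By Proposition \ref{prop: unfolding}, the same is true of $\cF_k\theta^r$. The coefficients of this series grow polynomially, by Theorem \ref{thm: Yun}(2) and \eqref{eq: uniform}. It is therefore holomorphic on the upper half-plane and at every cusp.
\end{proof}

\subsection{The constant term at the cusp $0$}
By the constant term at $0$ of a form $H$ of weight $W$, we mean that of $\tau^{-W}H(-1/\tau)$ at $\infty$. Since $4\mid W_k$ and $y^{1/2}\theta(iy)\to1$ as $y\to0$, the following proposition completes the proof of Theorem \ref{thm: modularity}.

\begin{proposition}\label{prop: constant term}
We have
\[
\lim_{y\to0}y^{dw}\cF_k(iy)=b^{-w}\prod_{v\in\Sigma}\vol(\Omega_v)\,\varepsilon_v(q_v^{-k})\ \prod_{j=1}^n\zeta_K(1-jk).
\]
\end{proposition}
\begin{proof}
For $f\in\Pol_n(\widehat\cO)$, put $Z(f)=\mathbf 1_\Omega(f)\prod_vZ_v(f,k)$. The product is the sum of $[\widehat\cO^n:I]^{-k}$ over the open submodules $I$ with $C_fI\subset I$. Each such condition is locally constant in $f$. By \eqref{eq: uniform}, $Z$ is a uniform limit of locally constant functions. By Lemma \ref{lemma: finite places} and Definition \ref{def: epsilon}, its mean is
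\[
\overline Z=\prod_{v\in\Sigma}\vol(\Omega_v)\,\varepsilon_v(q_v^{-k})\ \prod_{j=1}^n\zeta_K(jk).
\]

For $t>0$, let $\Phi_{k,t}(f)$ be $\disc(f)^{k-1/2}e^{-\pi tQ(f)}$ if $f$ has real roots, and $0$ otherwise. By Theorem \ref{thm: Yun}(2),
\[
\cF_k(iy)=\gamma_k^{nd}D_K^{n(k-1/2)}\sum_{f\in\Pol_n(\cO)}Z(f)\prod_\sigma\Phi_{k,y\sigma(\xi)}(\sigma f).
\]
Make the substitution $f\mapsto f_{(\sqrt y)}$. Up to a power of $y$, the sum becomes a Riemann sum for a fixed continuous and rapidly decreasing function, weighted by $Z$, and its mesh tends to $0$. The lattice $\Pol_n(\cO)$ has covolume $D_K^{n/2}$. Approximating $Z$ by periodic functions and summing over residue classes, we get
\begin{equation}\label{eq: asymptotic}
\cF_k(iy)\sim D_K^{n(k-1)}\,\overline Z\,\prod_\sigma\Bigl(\gamma_k^n\int_{\Pol_n(\R)}\Phi_{k,y\sigma(\xi)}(f)\,df\Bigr)\qquad(y\to0).
\end{equation}

We evaluate the integrals with Mehta's formula \cite[Chapter 17]{Meh},
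\[
\int_{\R^n}\Delta(\alpha)^{2k}e^{-|\alpha|^2/2}\,d\alpha=(2\pi)^{n/2}\prod_{j=1}^n\frac{(jk)!}{k!}.
\]
Since $df=|\Delta(\alpha)|\,d\alpha$ on each of the $n!$ chambers, it gives
\[
\gamma_k^n\int\Phi_{k,t}(f)\,df=\gamma_k^n\,t^{-w}(2\pi)^{-\nu k}\prod_{j=1}^n\frac{(jk-1)!}{(k-1)!}=t^{-w}\prod_{j=1}^n\gamma_{jk}.
\]
Finally, the functional equation reads $\gamma_{jk}^d\,\zeta_K(jk)=D_K^{1/2-jk}\zeta_K(1-jk)$. The total exponent of $D_K$ in \eqref{eq: asymptotic} is then $n(k-1)+n/2-(\nu+n)k=-w$. As $\Nm(\xi)D_K=b$, the result follows.
\end{proof}

\section{The ideal generated by the Iwasawa series}\label{sec: Iwasawa}

In this section, we vary $k$ and prove Theorem \ref{thm: ideal}, together with a bound on the polynomials that are needed. To compare forms of different weights, we multiply them by Eisenstein series of complementary weights.

\subsection{Iwasawa series of totally real fields}\label{subsec: Iwasawa series}
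Let $\langle\cdot\rangle\colon\Z_p^\times\to1+p\Z_p$ be the projection. Choose a positive integer $u$ that topologically generates the image under $\langle\cdot\rangle$ of the cyclotomic character of $K$. If $\mathfrak a$ is an ideal of $K$ prime to $p$, then $\langle\Nm\mathfrak a\rangle=u^a$ for some $a\in\Z_p$, and we put $[\mathfrak a]=(1+T)^a$. Thus,
\[
[\mathfrak a](u^k-1)=\Nm\mathfrak a^k\qquad\text{if }(p-1)\mid k.
\]
A prime $\fl\nmid p$ is inert in $K_\infty$ exactly when its exponent $a$ is a unit.

\begin{theorem}[Deligne--Ribet \cite{DR}]\label{thm: DR}
Let $F/K$ be a finite totally real extension with $F\cap K_\infty=K$. There is a unique $G_F\in\Lambda$ such that, for all positive $k$ divisible by $p-1$,
\[
G_F(u^k-1)=(u^k-1)\,\zeta_F(1-k)\prod_{\mathfrak p\mid p}(1-\Nm\mathfrak p^{k-1}).
\]
\end{theorem}

For $F=K=\Q$ and $u=1+p$, this series is a unit by the theorem of von Staudt and Clausen. We also need two standard facts on modular forms of a fixed weight.

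\begin{proposition}\label{prop: q-expansion}
Let $N\geq3$ be prime to $p$. Let $H$ be a holomorphic modular form of integral weight $W$ on $\Gamma(N)$, with rational Fourier coefficients. If the coefficient of $q^x$ lies in $\Z_{(p)}$ for all $x\leq WN^3/12$, then the constant term of $H$ at $0$ is integral over $\Z_{(p)}$.
\end{proposition}
\begin{proof}
The coefficients of $H$ have bounded denominators, and $[\SL_2(\Z):\Gamma(N)]\leq N^3$. By Sturm's theorem \cite{Stu}, they all lie in $\Z_{(p)}$. By the $q$-expansion principle \cite[Section 1.6]{Kat}, the expansions at the other cusps have coefficients in $\Z_{(p)}[\mu_N]$.
\end{proof}

\subsection{Transfer of congruences to the constant term}
From now on, $\Sigma=\Sigma_0\sqcup\{\fl\}$ and $\Psi$ are as in Theorem \ref{thm: ideal}. We can and do take $N_0$ prime to $p$. For $f\in\cP$, the field $F_f$ is totally ramified at $\fl$. Hence $F_f\cap K_\infty=K$, and $G_{F_f}$ is defined. Let $\fm=(p,T)$ be the maximal ideal of $\Lambda$.

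\begin{theorem}\label{thm: effective}
For every $M\geq1$ there is a constant $C_M$, depending only on $K$, $\xi$, $p$, $n$ and $M$, such that
\[
\Psi\in\fm^M+\bigl(G_{F_f}\ :\ f\in\cP,\ s(f)\leq C_MN_0^6\bigr).
\]
\end{theorem}

As the ideals of $\Lambda$ are closed, this implies Theorem \ref{thm: ideal}.

\begin{proof}
\emph{Step 1: choice of the weights.} Put $\rho=4(p-1)$. For a positive multiple $k_0$ of $\rho$ and $0\leq i<M$, let
\[
k_i=k_0+i\rho,\qquad t_i=u^{k_i}-1.
\]
The valuation $M'$ of $\prod_{i<j}(t_j-t_i)$ does not depend on $k_0$. Fix $k_0>\max(n,M+M')$, and put
\[
W=W_{k_{M-1}}+k_0,\qquad l_i=W-W_{k_i}.
\]
Each $l_i$ is divisible by $\rho$ and is at least $k_0$. Let $N=8N_0^2b^{n^2}$, which is prime to $p$, and define $C_M$ by $C_MN_0^6=WN^3/6$. Let $J$ be the ideal in the statement.

Let $E_l=1+2\zeta(1-l)^{-1}\sum_{j\geq1}\sigma_{l-1}(j)q^j$ be the Eisenstein series of level one and weight $l$. By Theorem \ref{thm: modularity} and \eqref{eq: order vs field}, the forms
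\[
H_i=t_i\,\cF_{k_i}\,\theta^r\,E_{l_i}\qquad(0\leq i<M)
\]
all have weight $W$ on $\Gamma(N)$, and they have rational coefficients.

\emph{Step 2: the Fourier coefficients.} Say that $A\in\Lambda$ \emph{represents} a tuple $(x_i)\in\Z_p^M$ if $x_i\equiv A(t_i)\pmod{p^{k_0-1}}$ for all $i$. This relation is compatible with sums and products.

In \eqref{eq: order vs field}, the factors at $v\mid p$ are congruent to $1$ modulo $p^{k-1}$, and so are the Euler factors in Theorem \ref{thm: DR}. Hence the tuple $(t_i\,\zeta_{R_f}(1-k_i))$ is represented by
\[
G_{F_f}\prod_{v\nmid p}B_{R_f\otimes\cO_v}\bigl(q_v^{-1}[v]\bigr).
\]

Next, we have $l_i=l-d\nu k_i$ for an integer $l$ independent of $i$. If $a$ is a positive integer prime to $p$, then $a^{l_i}$ is the value at $t_i$ of $a^l[a\cO]^{-\nu}$. It follows that $(\sigma_{l_i-1}(j))$ is represented by an element of $\Lambda$. By the remark after Theorem \ref{thm: DR}, the number $\zeta(1-l_i)^{-1}$ is congruent modulo $p^{l_i-1}$ to the value of a fixed power series over $\Z_p$ at $(1+p)^{l_i}-1$. Taking $a=1+p$ above, we see that this tuple is also represented by an element of $\Lambda$.

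Consequently, for every integer $s\geq0$, the coefficients of $q^{s/2}$ in the $H_i$ are represented by an element $A_s$ of the ideal generated by the $G_{F_f}$ with $s(f)\leq s$. In particular, $A_s\in J$ if $s/2\leq WN^3/12$.

\emph{Step 3: the constant terms.} The series $E_l$ has constant term $1$ at the cusp $0$. By Theorem \ref{thm: modularity}, the constant term of $H_i$ at $0$ is $c_\ast y_i$, where $c_\ast=b^{-n/2}\prod_v\vol(\Omega_v)$ and
\[
y_i=t_i\,b^{-\nu k_i}\prod_{v\in\Sigma}\varepsilon_v(q_v^{-k_i})\prod_{j=1}^n\zeta_K(1-jk_i)\in\Q.
\]
The algebraic number $c_\ast$ is a unit at all places above $p$. We have $\varepsilon_\fl(t)=\prod_{j=2}^n(1-t^j)$ and $T_j(t_i)=u^{jk_i}-1$. Consider
\[
\Psi'=\Psi\cdot[\xi\fd]^{-\nu}\prod_{j=2}^n\frac{1-[\fl]^{-j}}{T_j}.
\]
Here $[\fl]^{-j}=(1+T_j)^{-a}$ with $a\in\Z_p^\times$, so each fraction is a unit of $\Lambda$. Thus $\Psi'\in\Psi\Lambda^\times$. By Theorem \ref{thm: DR}, it represents $(y_i)$.

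\emph{Step 4: a linear combination.} The group $\Lambda/J$ is finite and killed by $p^M$. It is therefore enough to show that every homomorphism $\phi\colon\Lambda/J\to p^{-M}\Z_p/\Z_p$ vanishes on $\Psi'$.

The distinguished polynomial $\omega=\prod_i(T-t_i)$ lies in $\fm^M\subset J$. The module $\Lambda/\omega$ is free of rank $M$ over $\Z_p$, so $\phi$ lifts to a $\Z_p$-linear map $\Lambda/\omega\to p^{-M}\Z_p$. Evaluation at the $t_i$ embeds $\Lambda/\omega$ in $\Z_p^M$ with index $p^{M'}$. Hence there are $c_i\in p^{-M-M'}\Z_p$ such that
\[
\phi(A)=\sum_ic_iA(t_i)\bmod\Z_p\qquad\text{for all }A\in\Lambda.
\]
Changing the $c_i$ by elements of $\Z_p$, we may assume that they are rational. Since $p^{k_0-1}c_i\in\Z_p$, we have $\phi(A)=\sum c_ix_i\bmod\Z_p$ whenever $A$ represents $(x_i)$.

Let $H=\sum_ic_iH_i$. For $s/2\leq WN^3/12$, its coefficient of $q^{s/2}$ is congruent modulo $\Z_p$ to $\phi(A_s)=0$. By Proposition \ref{prop: q-expansion}, its constant term $c_\ast\sum c_iy_i$ at $0$ is integral over $\Z_{(p)}$. Therefore $\sum c_iy_i\in\Z_p$, which means that $\phi(\Psi')=0$.
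\end{proof}

\section{Vanishing of the $\mu$-invariant}\label{sec: mu}

In this section, we reduce Theorem \ref{thm: effective} modulo $p$. We first obtain a statement on the $p$-adic zeta functions of extensions of an arbitrary totally real field, and then translate it into one on class groups.

\subsection{Analytic invariants}
For nonzero $G\in\Lambda$, let $p^{\mu(G)}$ be the exact power of $p$ dividing $G$. Let $\lambda(G)$ be the order at $T=0$ of the reduction of $p^{-\mu(G)}G$ modulo $p$.

\begin{lemma}\label{lemma: Psi mod p}
If $\mu(G_K)=0$, then $\mu(\Psi)=0$.
\end{lemma}
\begin{proof}
It suffices to see that each factor of $\Psi$ is nonzero in the domain $\F_p[[T]]$. For $G_K(T_j)$, this holds because $T_j$ is a nonzero element of $T\F_p[[T]]$. For $v\nmid p$, the integer $q_v$ is not a root of unity, so $[v]=(1+T)^a$ with $a\neq0$. The reduction of $[v]^{-1}$ is then nonconstant, and hence transcendental over $\F_p$. As $\varepsilon_v$ has constant term $1$, the reduction of $\varepsilon_v([v]^{-1})$ is nonzero.
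\end{proof}

\begin{theorem}\label{thm: analytic}
Let $K$ be a totally real field with $\mu(G_K)=0$, and let $n$, $S$ and $(A_v)_{v\in S}$ be as in Theorem \ref{thm: main}. There is a constant $\lambda_0$ with the following property. For large $X$, the number of totally real extensions $F/K$ of degree $n$ with Galois group $S_n$ such that
\[
D_F\leq X,\qquad F\otimes_KK_v\simeq A_v\ \ (v\in S),\qquad\mu(G_F)=0,\qquad\lambda(G_F)\leq\lambda_0
\]
is $\gg X^{1/(6dn(n-1))}(\log X)^{-2}$.
\end{theorem}
\begin{proof}
Form $\Sigma_0$ by adding to $S$ two further primes not dividing $p$. At these primes, let $A_v$ be the unramified algebras with residue degrees $(n-1,1)$ and $(2,1,\dots,1)$.

For $v\in\Sigma_0$, choose an integral generator $\alpha_v$ of $A_v$, let $f_v$ be its characteristic polynomial, and put $R_v=\cO_v[\alpha_v]$. If $f$ is close enough to $f_v$, Hensel's lemma gives a root of $f$ in $\alpha_v+vR_v$. By Nakayama's lemma, this root generates $R_v$, so that $\cO_v[z]/(f)\simeq R_v$. The class of $f_v$ modulo a high power of $v$ is thus a local condition $\Omega_v$. These conditions determine $\Psi$. By Lemma \ref{lemma: Psi mod p}, we have $\mu(\Psi)=0$. Put $\lambda_0=\lambda(\Psi)$ and $M=\lambda_0+1$.

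Let $\fl\notin\Sigma_0$ be a prime not dividing $pn$ that is inert in $K_\infty$, and let $\Omega_\fl$ be a class of Eisenstein polynomials modulo $\fl^2$. We can take $N_0\ll\Nm\fl^2$. Here and below, the implied constants are independent of $\fl$. The ideal $(p,T^M)$ contains $\fm^M$, but it does not contain $\Psi$. By Theorem \ref{thm: effective}, there is $f\in\cP$ with
\[
s(f)\ll\Nm\fl^{12}\qquad\text{and}\qquad G_{F_f}\notin(p,T^M).
\]
The field $F=F_f$ has the prescribed completions, and it satisfies $\mu(G_F)=0$ and $\lambda(G_F)\leq\lambda_0$. Its Galois group over $K$ is transitive, and contains an $(n-1)$-cycle and a transposition. It is therefore $S_n$.

The roots of all the conjugates of $f$ are real and are $\ll s(f)^{1/2}\ll\Nm\fl^6$. Hence,
\[
D_F\leq D_K^n\,\Nm(\disc f)\ll\Nm\fl^{6dn(n-1)}.
\]
A prime $\fl\nmid p$ is inert in $K_\infty$ as soon as it is inert in the first layer. By Chebotarev's theorem, there are $\gg X^{1/(6dn(n-1))}/\log X$ primes $\fl$ for which the construction gives $D_F\leq X$. The field $F$ is ramified at $\fl$, so it arises from $\ll\log X$ of these primes. The result follows.
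\end{proof}

\begin{remark}
Taking $\Sigma_0=\emptyset$ in this argument gives an explicit bound. For every prime $\fl\nmid p$ that is inert in $K_\infty$, there is a totally real extension $F/K$ of degree $n$, totally ramified at $\fl$, with
\[
\mu(G_F)=0,\qquad\lambda(G_F)\leq\lambda(G_K)\sum_{j=1}^np^{v_p(j)}.
\]
For $p>n$, the bound is $n\lambda(G_K)$. In this version we do not control the Galois group.
\end{remark}

\subsection{Class groups}
The passage to class groups uses the following known result.

\begin{proposition}\label{prop: main conjecture}
Let $F$ be as in Theorem \ref{thm: DR}, and suppose that $[F(\mu_p):F]=2$. Then
\[
\mu(G_F)\leq\mu(F(\mu_p))\leq2\mu(G_F),\qquad\lambda(F(\mu_p))\leq2\lambda(G_F).
\]
\end{proposition}
\begin{proof}
Complex conjugation splits the invariants of $F(\mu_p)$ as $\mu^++\mu^-$ and $\lambda^++\lambda^-$. The Teichm\"uller character is the only odd character of $F(\mu_p)/F$. Thus, Theorems 1.2 and 1.4 of \cite{Wil} give $\lambda^-=\lambda(G_F)$ and $\mu^-=\mu(G_F)$. Kummer duality gives $\mu^+\leq\mu^-$ and $\lambda^+\leq\lambda^-$, see \cite[Chapter XI, Section 4]{NSW}.
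\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
We have $L=K(\mu_p)$, so Proposition \ref{prop: main conjecture} shows that $\mu(G_K)=0$. Let $F$ be one of the fields given by Theorem \ref{thm: analytic}. Its normal closure over $K$ is totally real, and hence linearly disjoint from $L$ over $K$. Thus $FL/L$ has degree $n$ and Galois group $S_n$. Since $FL=F(\mu_p)$ is quadratic over $F$, Proposition \ref{prop: main conjecture} gives $\mu(FL)=0$ and $\lambda(FL)\leq2\lambda_0$. The count follows from the one in Theorem \ref{thm: analytic}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: abelian}]
The field $L$ is CM, and $\mu(L)=0$ by \cite{FW}. The first assertion follows from Theorem \ref{thm: main}, with $L'=FL$.

Let $E/L'$ be an elliptic curve with a rational point of order $p$. As $\mu_p\subset L'$, the Galois action on $E[p]$ is unipotent, so $L'(E[p^\infty])/L'$ is a pro-$p$ extension. Conjecture A asserts that the dual of the fine Selmer group of $E$ over the cyclotomic $\Z_p$-extension of $L'$ is finitely generated over $\Z_p$. For such curves, it is equivalent to $\mu(L')=0$ by \cite[Theorem 3.4]{CS}.
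\end{proof}

\end{document}
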